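\documentclass[a4paper]{amsart}
\usepackage{amssymb,hyperref}

\def\d{{\rm d}}
\def\g{{\mathfrak g}}
\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\sg{{\sf g}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Positive Liouville Entropy on Nilmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be the $8$-dimensional, $4$-step nilpotent group generated by the polynomial paths in the Heisenberg group and by translation of their parameter. We give explicit left-invariant riemannian metrics on $G$ whose geodesic flows have positive Liouville entropy on every compact quotient. Their Euler flows have a return map close to a kicked top. We prove that kicked tops with a strong monotone twist have positive metric entropy, as do their perturbations. As a second consequence, there are compact nilmanifolds on which every left-invariant riemannian metric has positive Liouville entropy.
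\end{abstract}

\keywords{Geodesic flows, metric entropy, nilmanifolds, Lyapunov exponents, kicked top}

\maketitle

\section{Introduction}

Let $\Sigma=D\backslash G$ be a compact nilmanifold, where $D$ is a lattice in a simply connected nilpotent Lie group $G$. A metric on $\Sigma$ is called {\it left-invariant} if its lift to $G$ is. Its {\it Liouville entropy} is the entropy of the geodesic flow with respect to the normalized volume on the unit sphere bundle $S\Sigma$. By Pesin's formula~\cite{Pesin}, this is positive exactly when the geodesics with a positive Lyapunov exponent fill a set of positive volume.

\medskip
\noindent
{\bf Question}: {\it Can a left-invariant metric on a compact nilmanifold have positive Liouville entropy?}
\medskip

The question for topological entropy has been studied in several papers. Butler proved that this entropy vanishes when $G$ is $2$-step nilpotent~\cite{B1}, and found $3$-step examples where it does not~\cite{B2}. Montgomery, Shapiro and Stolin~\cite{MSS} proved the algebraic non-integrability of the Carnot flow on the group $T_4$ of unipotent triangular $4\times4$ matrices. Butler and Gelfreich~\cite{BG} found horseshoes in Euler flows of $T_4$, and Butler~\cite{B3} extended this to the standard Carnot metric. These horseshoes have measure zero, so they do not bear on the question above. Positive metric entropy near integrable systems has been obtained by specially designed smooth perturbations~\cite{BT,BCI,S2}. That freedom is not available here, since an Euler flow is a quadratic vector field with finitely many parameters.

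To state our first result, let $\g$ be the Lie algebra with basis $P$, $X_0,X_1$, $Y_0,Y_1$, $Z_0,Z_1,Z_2$ whose non-zero brackets are
$$[X_i,Y_j]=Z_{i+j},\quad [P,X_1]=X_0,\quad [P,Y_1]=Y_0,\quad [P,Z_j]=jZ_{j-1}.$$
It is $4$-step nilpotent. Its structure constants are integers, so its group $G$ has lattices. Denote the corresponding coordinates on $\g^*$ by lower-case letters. For $\nu>0$ the form
\begin{equation}\label{eq:h}
\begin{split}
2h_\nu={}&p^2+3z_0^2+z_1^2+z_2^2+z_0z_1-3z_0z_2-z_1z_2\\
&+(\tfrac1{10}+\nu)(x_0^2+y_0^2)+\tfrac1{10}(x_1^2+y_1^2)
\end{split}
\end{equation}
is positive definite, and so defines a left-invariant riemannian metric.

\begin{theorem}\label{thm:main}
For all sufficiently small $\nu>0$, the metric defined by $h_\nu$ has positive Liouville entropy on every compact quotient $D\backslash G$.
\end{theorem}

On some larger nilmanifolds the metric need not be chosen at all.

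\begin{theorem}\label{thm:all}
There are compact nilmanifolds, with metabelian fundamental group, on which every left-invariant riemannian metric has positive Liouville entropy.
\end{theorem}

These metrics are real-analytic and locally homogeneous, and their universal covers have polynomial volume growth. We do not know whether $3$-step examples exist; in particular, the question remains open for $T_4$.

Both theorems rest on a result about maps of the unit sphere $S^2\subset\R^3$. Let $\theta$ be the longitude and $J\in[-1,1]$ the height, so that $\d\theta\wedge\d J$ is the area form. Given $\omega\in C^4[-1,1]$, put
$$T_{K,\alpha}(\theta,J)=(\theta+K\omega(J)+\alpha,\,J).$$
For $\omega(J)=J$, the composition of this twist with a rotation is the {\it kicked top} of Haake, Ku\'s and Scharf~\cite{HKS}. The exponents of such maps were investigated by Ledrappier, Shub, Sim\'o and Wilkinson~\cite{LSSW}.

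\begin{theorem}\label{thm:top}
Assume that $\omega'>0$ and that $R$ is a rotation which does not map the polar axis to itself. For each $\epsilon>0$ there are a number $K_0$ and a $C^4$ neighbourhood ${\mathcal U}$ of $R$ with the following property. For all $K\geq K_0$, all $\alpha$ and all area-preserving $S\in{\mathcal U}$, the entropy of $T_{K,\alpha}\circ S$ with respect to normalized area is at least $(1-\epsilon)\log K$.
\end{theorem}

The closest earlier result is the recent theorem of OpenAI~\cite{OAI} that the standard map has positive metric entropy at all large parameters; see also Slijep\v{c}evi\'c~\cite{Sl}. We owe the plan of our proof to that work: measure the shortfall from maximal growth, exclude sharp cancellations, and exploit the independence of past and future across a stretch of fast growth. Those papers concern the sine map of the torus, and none of their results is used below. Here cancellations are excluded by the sign of the twist, and the argument is closed by a single inequality for the mean shortfall.

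Theorem \ref{thm:main} is proved by reducing the Euler flow to a spin coupled to a quartic oscillator. The oscillator lingers near an inflection point of its potential, for a time that depends on the spin, and then makes a short excursion. The wait twists the sphere of spins and the excursion rotates it. Section \ref{sec:con} carries out this reduction, section \ref{sec:top} proves Theorems \ref{thm:top} and \ref{thm:main}, and section \ref{sec:all} proves Theorem \ref{thm:all}.

\section{The construction on Lie($G$)${}^*$}\label{sec:con}

\subsection{Euler flows and Liouville entropy}

The dual of a Lie algebra $\g$ carries the Poisson bracket $\{f,h\}(\xi)=-\langle\xi,[\d f,\d h]\rangle$. A left-invariant metric is given by a positive-definite quadratic form $h$ on $\g^*$. The hamiltonian flow of $h$ is its {\it Euler flow}.

\begin{lemma}\label{lem:euler}
If the Euler flow has a positive Lyapunov exponent on a set of positive Lebesgue measure in $\g^*$, then the metric has positive Liouville entropy on every compact quotient $\Sigma$.
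\end{lemma}

\begin{proof}
The Euler vector field is homogeneous, so the hypothesis also holds on the ellipsoid $\{2h=1\}$. Left translation identifies $S\Sigma$ with $\Sigma\times\{2h=1\}$. Projection to the second factor is a submersion that carries the geodesic flow to the Euler flow. Hence the geodesic flow has a positive exponent on a set of positive volume, and Pesin's formula applies.
\end{proof}

\subsection{Poisson geometry of $\g^*$}

Return to the algebra of Theorem \ref{thm:main}. The functions $k_1=z_0$ and $k_2=z_2-z_1^2/z_0$ are Casimirs. On the open set where both are positive, put $\zeta_j=y_j+ix_j$ and
$$q=z_1/z_0,\qquad a_1=\zeta_0/\sqrt{k_1},\qquad a_2=(\zeta_1-q\zeta_0)/\sqrt{k_2}.$$
The commutation relations show that $(q,p)$ and $({\rm Re}\,a_j,{\rm Im}\,a_j)$, $j=1,2$, are three mutually commuting canonical pairs. Together with $k_1,k_2$ they form a coordinate system.

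The function $I=\frac12(|a_1|^2+|a_2|^2)$ generates the simultaneous rotation of $\zeta_0$ and $\zeta_1$, which preserves $h_\nu$. For fixed $k_1,k_2,I>0$, the quotient by this rotation is $T^*\R\times S^2$, with coordinates $q,p$ and
$$\sigma=\frac1{2I}\left(2\,{\rm Re}\,\bar a_1a_2,\ 2\,{\rm Im}\,\bar a_1a_2,\ |a_1|^2-|a_2|^2\right).$$
Its symplectic form is $\d q\wedge\d p$ plus a constant multiple of the area form. We write $J=\sigma_3$.

\subsection{The hamiltonians}

When $k_1=k_2=1$ we have $(z_0,z_1,z_2)=(1,q,1+q^2)$ and $\zeta_1=a_2+qa_1$. Up to an additive constant, (\ref{eq:h}) becomes
$$2h_\nu=p^2+q^4-q^3+I\nu\sigma_3+\tfrac{I}{10}\left(2q\sigma_1+q^2(1+\sigma_3)\right).$$
The spin obeys
\begin{equation}\label{eq:spin}
\dot\sigma=(\nu e_3+\Omega(q))\times\sigma,\qquad \Omega(q)=(q/5,\ 0,\ q^2/10).
\end{equation}
Fix $K>0$. For small $\epsilon>0$ set $\nu=K\epsilon^{1/2}$ and $I=\epsilon^3/\nu$, and consider the energy level
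\begin{equation}\label{eq:level}
p^2=q^3-q^4+\epsilon^3(2-J)-\tfrac{I}{10}\left(2q\sigma_1+q^2(1+J)\right).
\end{equation}

\begin{lemma}\label{lem:return}
The return map of the sphere $\{q=\epsilon^{1/2},\,p>0\}$ in the level (\ref{eq:level}) is defined and area-preserving for small $\epsilon$. As $\epsilon\to0$ it converges in $C^4$ to $T_{K,0}\circ R$. Here $\omega(J)=c(2-J)^{-1/6}$ with $c>0$, and $R$ is a rotation that is independent of $K$ and does not map the polar axis to itself.
\end{lemma}

\begin{proof}
On $0\leq q\leq\frac12$ we use $q$ as the time variable. There the last term of (\ref{eq:level}) and its $\sigma$-derivatives are $O(\epsilon^{5/2}q)=O(\epsilon^{1/2})(q^3+\epsilon^3)$. By Gronwall's inequality, two vector fields on $S^2$ that are bounded in $L^1(\d q;C^5)$ and close in $L^1(\d q;C^4)$ have $C^4$-close flows.

On $\epsilon^{1/2}\leq q\leq\frac12$ we have $1/|p|=(q^3-q^4)^{-1/2}(1+o(1))$ in $C^5(S^2)$, and $\nu\int\d q/|p|=O(\epsilon^{1/4})$. The passage through $q\geq\frac12$ takes a bounded time and is a regular perturbation of the case $\epsilon=0$. So the passage through $q\geq\epsilon^{1/2}$ converges to the rotation $R$ obtained by solving $\dot\sigma=\Omega(q)\times\sigma$ along the homoclinic orbit $q=4/(4+t^2)$, $t\in\R$.

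On $0\leq q\leq\epsilon^{1/2}$ we have $1/|p|=(q^3+\epsilon^3(2-J))^{-1/2}(1+o(1))$ in $C^5(S^2)$, and $\int|\Omega|\,\d q/|p|=O(\epsilon^{1/4})$. For $q\leq0$, the substitution $q=\epsilon\bar q$, $t=\epsilon^{-1/2}\bar t$ gives a regular perturbation of $\bar q''=\frac32\bar q^2$, $\sigma'=Ke_3\times\sigma$. So the passage through $q\leq\epsilon^{1/2}$ converges to the map that turns each parallel through the angle
$$2K\int_{-(2-J)^{1/3}}^\infty\frac{\d\bar q}{\sqrt{\bar q^3+2-J}}=Kc\,(2-J)^{-1/6}.$$
The return map preserves area because $\d q\wedge\d p$ vanishes on the section.

It remains to follow the north pole under $R$. Along the homoclinic orbit, $\int\Omega_1\,\d t=2\pi/5$ and $\int\Omega_3\,\d t=\pi/10$. The first equality keeps $\sigma_3\geq\cos(2\pi/5)>0$. The function $w=\sigma_1+i\sigma_2$ solves $\dot w=i\Omega_3w-i\Omega_1\sigma_3$, so
$$iw(\infty)=\int_\R\exp\Big(i\int_t^\infty\Omega_3\Big)\,\Omega_1\sigma_3\,\d t$$
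has positive real part. Thus $Re_3\neq\pm e_3$.
\end{proof}

\section{Analysis of the kicked top}\label{sec:top}

To prove Theorem \ref{thm:top}, it suffices to treat an arbitrary sequence of maps $f=T\circ S$, where $T=T_{K,\alpha}$, $K\to\infty$ and $S\to R$ in $C^4$. The symbol $o(1)$ refers to this sequence, and assertions are made for all its sufficiently late terms. Constants $C,c>0$ do not depend on the term. The normalized area of a set $A$ is written $|A|$.

Rotations about the polar axis can be absorbed in $\alpha$ by a conjugation. So we may assume that $R$ is a rotation about the second axis and that $H=J\circ S$ converges to
$$H_\beta=J\cos\beta+\rho\sin\beta\cos\theta,\qquad \rho=\sqrt{1-J^2},\quad \sin\beta\neq0.$$
The past is described by $\tilde f=T^{-1}\circ S^{-1}$, because $\tilde f^j\circ S=S\circ f^{-j}$. This map has the same form as $f$, with $(\omega,\beta)$ replaced by $(-\omega,-\beta)$. The sign of $\omega'$ matters only at the very end of lemma \ref{lem:cancel}, so the estimates below hold for $\tilde f$ too. We mark its objects with a tilde.

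Choose $M=CK$ with $\|Df\|,\|D\tilde f\|\leq M$. Let $\sg$ be the pull-back of the round metric by $f$. The pull-back by $T$ adds $2K\omega'\rho^2\,\d\theta\,\d J+K^2\omega'^2\rho^2\,\d J^2$ to the round metric. Hence, for $1\leq k\leq4$,
\begin{equation}\label{eq:bounds}
\|f\|_{C^k}\leq CM^k,\quad \|\sg\|_{C^3}\leq CM^2,\quad \sg=K^2\omega'(H)^2(1-H^2)\,\d H^2+O(K).
\end{equation}

\subsection{The loss of expansion}

For $z\in S^2$ and integers $a\leq b$, define the {\it loss}
$$\ell(a,b)=b-a-\log_M\|Df^{b-a}(f^az)\|\in[0,b-a].$$
A unimodular $2\times2$ matrix has the same norm as its inverse. It follows that $\ell(a,b)\geq\ell(a,t)+\ell(t,b)$ for $a\leq t\leq b$, and that moving an endpoint by one changes $\ell$ by at most $2$.

Let $v_j(z)$ be a line that is most contracted by $Df^j(z)$. For a unit vector $w$ we have $|Df^jw|\geq\|Df^j\|\sin\angle(w,v_j)$. This gives
\begin{align}
\sin\angle(v_i,v_j)&\leq M^{-2i+\ell(0,i)+\ell(0,j)}&&(0<i\leq j),\label{eq:angle}\\
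\ell(-i,j)&\leq\ell(-i,0)+\ell(0,j)-\log_M\sin\angle(v_{-i},v_j)&&(i,j>0),\label{eq:join}
\end{align}
and the analogue of (\ref{eq:angle}) for negative times.

Call $z$ {\it forward $(\delta,n)$-regular} if $\ell(0,j)\leq\delta j$ for $1\leq j\leq n$. Backward regularity is defined in the same way from $\ell(-j,0)$. Call $z$ {\it clean} if $|\partial_\theta H(z)|\geq1/\log K$. The points that are not clean have area $o(1)$. At a clean point, $\rho(z)$, $\rho(Sz)$ and the angle between $\ker\d J$ and $\ker\d H$ are all at least $c/\log K$. Also, $z$ is clean for $f$ exactly when $Sz$ is clean for $\tilde f$.

\begin{lemma}\label{lem:add}
Let $\delta\leq\frac1{10}$ and $n,n'\geq1$.
\begin{enumerate}
\item If $z$ is forward $(\delta,n)$-regular, then $\angle(v_n,\ker\d H)\leq K^{-1/2}$. If $z$ is backward $(\delta,n')$-regular, then $\angle(v_{-n'},\ker\d J)\leq K^{-1/2}$.
\item If $z$ has both properties and is clean, then $\ell(-n',n)\leq\ell(-n',0)+\ell(0,n)+o(1)$, uniformly in $n,n'$.
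\item If $n$ is fixed and $z,\ldots,f^{n-1}z$ are clean, then $\ell(0,n)=o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Summing (\ref{eq:angle}) over consecutive indices gives $\angle(v_1,v_n)\leq CM^{-2+3\delta}$. Since $Df$ is bounded on $\ker\d H$, we also have $\angle(v_1,\ker\d H)\leq CM^{-1+\delta}$. Likewise $Df^{-1}$ is bounded on $\ker\d J$. This proves (1), and (2) follows from (\ref{eq:join}). For $n=1$, (3) follows from (\ref{eq:bounds}). The general case follows from (2) by induction.
\end{proof}

We shall locate contracted directions by the following series. Let $F_0(y,x)$ be a local parametrization of $S^2$ that pulls the area form back to $\d y\wedge\d x$. Put
$$F_j=f^j\circ F_0,\qquad u_j=\partial_yF_j,\qquad r_j=\langle\partial_xF_j,u_j\rangle/|u_j|^2.$$
Preservation of area gives $\partial_xF_j-r_ju_j=u_j^\perp/|u_j|^2$, where $\perp$ is the positive quarter turn. Applying $Df$, we find
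\begin{equation}\label{eq:delta}
\Delta_j:=r_{j+1}-r_j=\frac{\sg(u_j^\perp,u_j)}{|u_j|^2\,\sg(u_j,u_j)},\qquad |\Delta_j|\leq\frac{M}{|u_j||u_{j+1}|}.
\end{equation}

\subsection{The stable foliation}

The next lemma is in the spirit of the finite-time stable leaves of Benedicks and Carleson~\cite{BC}.

\begin{lemma}\label{lem:fol}
Let $\eta>0$ be small enough. There is a function $r(\theta,J)$ with $\|r\|_{C^1}\leq K^{1/10}$ and the following property. Let $z$ be clean and forward $(3\eta,n)$-regular. If $z'$ lies on the integral curve of $X=\partial_J-r\partial_\theta$ through $z$, and $|J(z')-J(z)|\leq K^{-1/2}$, then $\ell(0,n)(z')\geq\ell(0,n)(z)-1$.
\end{lemma}

\begin{proof}
Take $(y,x)=(\theta,J)$, so that $r_0=0$ and $|u_0|=\rho$. Let $\chi$ be a smooth function with values in $[0,1]$ that vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Set
$$\chi_j=\prod_{i=0}^{j}\chi\big(M^{-i+4\eta(i+1)}|u_i|\big),\qquad r=\sum_{j\geq0}\chi_{j+1}\Delta_j.$$
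Write $\lesssim$ for an inequality up to a factor $M^{C\eta(j+1)}$, with $C$ absolute. On the support of $\chi_{j+1}$, the chain rule gives $|Du_i|\lesssim M^{2i}$ for $i\leq j$. Since $|u_{j+1}|^2=\sg(u_j,u_j)$, it follows from (\ref{eq:bounds}) and (\ref{eq:delta}) that
$$|\Delta_j|\lesssim M^{-2j},\qquad |D\Delta_j|\lesssim M^{-j},\qquad |D\chi_{j+1}|\lesssim M^j.$$
So the series converges in $C^1$, and $\|r\|_{C^1}\leq K^{1/10}$ if $\eta$ is small.

Suppose that $\chi_n=1$ near a point, and let $j\leq n$. At that point $|r-r_j|\lesssim M^{-2j}$ and $|D(r-r_j)|\lesssim M^{-j}$. Therefore
$$Df^jX=u_j^\perp/|u_j|^2+(r_j-r)u_j$$
satisfies $|Df^jX|\lesssim M^{-j}$ and $|\partial_\theta(Df^jX)|\lesssim1$. As $[X,\partial_\theta]=(\partial_\theta r)\partial_\theta$, we have $Xu_j=\partial_\theta(Df^jX)+(\partial_\theta r)u_j$. Hence $|X\log|u_j||\leq2K^{1/10}$.

By lemma \ref{lem:add}(1), $|u_j(z)|\geq M^{(1-3\eta)j}/(\log K)^C$ for $0\leq j\leq n$. So at $z$ every argument of $\chi$ in $\chi_n$ exceeds $4$. A continuity argument now shows that, between $z$ and $z'$, each $|u_j|$ changes by a factor $1+o(1)$ and $\chi_n$ stays equal to $1$. Finally $Df^n\partial_J=Df^nX+ru_n$ gives $\|Df^n(z')\|\leq K^{1/2}|u_n(z')|\leq M\|Df^n(z)\|$.
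\end{proof}

\subsection{The past and the future are nearly independent}

Let $\eta$ be as in lemma \ref{lem:fol}. Let $A_n$ be the set of points that are not forward $(\eta,n)$-regular, and $A_n'$ the set of points that are not forward $(\eta/2,n)$-regular. Define $B_n$ and $B_n'$ in the same way from backward regularity.

\begin{lemma}\label{lem:indep}
For each fixed $s>0$, uniformly in $n$ and $n'$,
$$|A_n\cap B_{n'}|\leq Cs^{-1}|A_n'||B_{n'}'|+Cs|B_{n'}'|^{1/2}+o(1).$$
The constant $C$ does not depend on $s$.
\end{lemma}

\begin{proof}
Cut the sphere into bands whose $J$-width lies between $\frac12K^{-1/2}$ and $K^{-1/2}$. A {\it leaf} is an integral curve of $X$ that crosses one band. Label a leaf by its longitude $\psi$ at the bottom of the band. Then $\partial_\theta\psi=1+o(1)$ and $\partial_J\psi=O(K^{1/10})$. Let $\hat A$ be the union of the leaves contained in $A_n'$. Let $\hat B$ be the union of the leaves for $\tilde f$ that are contained in $S(B_{n'}')$.

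Discard the points $z$ for which some $f^iz$ with $|i|\leq10/\eta$ is not clean. They have area $o(1)$. Let $z\in A_n$ be one of the remaining points, and let $\tau$ be the first time at which $\ell(0,\tau)>\eta\tau$. By lemma \ref{lem:add}(3), $\tau>10/\eta$. So $fz$ is clean and forward $(2\eta,\tau-1)$-regular, and its loss over $\tau-1$ steps is at least $\eta\tau-2$. By lemma \ref{lem:fol}, $fz\in\hat A$. The losses for $\tilde f$ at $Sz$ differ by $o(1)$ from the backward losses at $z$. Hence the same argument gives $T^{-1}z=\tilde f(Sz)\in\hat B$ if $z\in B_{n'}$. It is thus enough to bound $|f^{-1}\hat A\cap T\hat B|$.

The image under $T$ of a leaf of $\hat B$ is a spiral with $\d J/\d\theta\asymp1/K$, which makes about $K^{1/2}$ turns. Consider one turn, and let $\rho$ be evaluated at any of its points. Remove the part where $\rho|\sin\theta|<s$, whose $\theta$-length is at most $Cs/\rho$. What remains is a bounded number of arcs on which $|\d H/\d\theta|\geq cs$. The $S$-image of such an arc is a graph over $J$ whose slope is bounded in terms of $s$. So along its $f$-image, $\d\psi/\d J\asymp K$. In each band the part of this image that lies in $\hat A$ therefore has $J$-length at most $C$ times the area of $\hat A$ in the band. Summing over the bands, we see that $f^{-1}\hat A$ occupies a proportion at most
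$$C|\hat A|/s+Cs/\rho$$
of the turn. Now integrate over the leaves of $\hat B$ and use $\int_{\hat B}\rho^{-1}\leq C|\hat B|^{1/2}$.
\end{proof}

\subsection{Sharp cancellations are rare}

Let $V_m(\eta')$ be the set of points at which
$$\ell(-m,0)\leq\eta'm,\qquad \ell(0,m)\leq\eta'm,\qquad \angle(v_{-m},v_m)\leq M^{-m}.$$
At such a point the future undoes much of the expansion achieved in the past.

\begin{lemma}\label{lem:cancel}
There are $\eta'>0$ and $m_0$ such that $|V_m(\eta')|\leq m^{-3}$ for all $m\geq m_0$ and all sufficiently large $K$.
\end{lemma}

\noindent{\bf Remark.} The stable direction of an area-preserving map usually fails to be twice differentiable; this is Anosov's obstruction, studied in~\cite{HK}. We compute the shape of this failure at small scales. On a large subset of $V_m$, the shapes for the future and for the past would have to agree, and the monotonicity of $\omega$ forbids this.

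\begin{proof}
Fix a small absolute constant $\delta$, and then $\eta'$ much smaller than $\delta$. Suppose that $|V_m(\eta')|>m^{-3}$ along a subsequence on which $m\to\infty$. Take finitely many parametrizations $F_0(y,x)$ so that every tangent line is uniformly transverse to $\partial_y$ in one of them. By Fubini's theorem, one of them has a segment $\{x={\rm const},\ 0\leq y\leq1\}$ that contains a set $E\subset V_m(\eta')$ of length at least $cm^{-3}$, on which $\angle(\partial_y,v_m)\geq c$. Let $\mu$ be normalized length on $E$.

Define $u_j,r_j$ from $F_j=f^jF_0$, and $\tilde u_j,\tilde r_j$ from $\tilde F_j=\tilde f^jSF_0$. Let $\theta_j,J_j$ be the coordinates of $F_j$. On $E$, both $|u_m|$ and $|\tilde u_m|$ are at least $cM^{(1-\eta')m}$. The map $DF_m$ sends $\partial_x-r_m\partial_y$ to a vector of length $1/|u_m|$, and likewise for $\tilde F_m$. So these directions are within $CM^{-2(1-\eta')m}$ of $v_m$ and $v_{-m}$, respectively, and
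\begin{equation}\label{eq:match}
|r_m-\tilde r_m|\leq CM^{-m}\quad\hbox{on }E.
\end{equation}
Call $j\in[1,m)$ a {\it Pliss time} of $y\in E$ if
$$|u_j|\geq M^{(1-\delta)(j-i)}|u_i|\ \ (0\leq i\leq j),\qquad |u_i|\geq M^{(1-\delta)(i-j)}|u_j|\ \ (j\leq i\leq m).$$
The sequence $i-\log_M|u_i|$ is non-decreasing, and its total increase is at most $2\eta'm$. Hence all but $4\eta'm/\delta$ times are Pliss times. Steps 1 and 2 below apply equally to the tilde objects.

\medskip
\noindent{\it Step 1: estimates at a Pliss time.}
Let $j$ be a Pliss time of $y_0$, and put $U=|u_j(y_0)|$. We claim that the following hold on the interval $|y-y_0|\leq M^{3/4}/U$.
\begin{enumerate}
\item[(a)] Each $|u_i|$, $i\leq j$, is constant up to a factor $1+o(1)$.
\item[(b)] So is $\partial_y\theta_j$. Moreover $\rho(F_j)\geq cM^{-\delta}$, $\rho(F_j)|\partial_y\theta_j|=(1+o(1))U$, and $J_j$ varies by $o(1)$.
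\item[(c)] $|\partial_y^3r_j|\leq M^{-0.9}U$.
\end{enumerate}
Rescale $(y,x)$ to $(Uy,x/U)$. This multiplies each $r_i$ by $U^2$. Primes will denote derivatives in the new variable. For $i<j$ put $l=j-i$ and $\lambda_i=M^{-(1-\delta)l}$. At $y_0$ we have $M^{-l}\leq|F_i'|\leq\lambda_i$. We show by induction on $i<j$ that
$$|F_i^{(k)}|\leq C_1(M^\delta\lambda_i)^k\quad(k=2,3,4),\qquad |F_i'-F_i'(y_0)|=o(M^{-l})$$
on the whole interval. The second estimate follows from the first by integration. In the chain rule for $F_{i+1}^{(k)}$, the term that contains $D^kf$ is at most $C(2M\lambda_i)^k=C(2M^\delta\lambda_{i+1})^k$. All other terms are $O(M^{k-1}(M^\delta\lambda_i)^k)$, which is of smaller order. This closes the induction.

By (\ref{eq:bounds}), the $k$-th derivatives of $|F_i'|^2$, of $M^{-2}\sg(F_i',F_i')$ and of $M^{-2}\sg(F_i'^\perp,F_i')$ are $O(M^{-(k+2)l+C\delta l})$ for $0\leq k\leq3$. The first two of these functions are at least $M^{-2l}$ at $y_0$, so they are constant up to a factor $1+o(1)$. This proves (a). By (\ref{eq:delta}) it also gives $|\Delta_i'''|\leq CM^{-l+C\delta l}$, and summation over $i$ yields (c). The constants in these exponents are absolute, which is what fixes $\delta$.

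For (b), write $F_j=T\circ\gamma$ with $\gamma=S\circ F_{j-1}$. Then $|\gamma'|\leq CM^{-1+\delta}$ and $|\gamma''|\leq CM^{-2+4\delta}$. Since $|F_j'|=1+o(1)$, this forces $\rho\geq cM^{-\delta}$ and $\rho|\theta_j'|=1+o(1)$. It also gives $|J_j'|\leq CM^{-1+\delta}$ and $|\theta_j''|\leq M^{-1+C\delta}$. The claim follows.

Return to the original scale. Suppose that $j$ is a Pliss time of $y$ and that $|\rho\sin\theta|\geq c$ at $F_j(y)$. By (\ref{eq:delta}), $\sum_{j<i<m}|\Delta_i|\leq CM^{-2+3\delta}|u_j|^{-2}$. By (b), $u_j$ is asymptotic to $(\partial_y\theta_j)\,\partial_\theta$, so (\ref{eq:bounds}) allows us to evaluate $\Delta_j$. The result is
\begin{equation}\label{eq:W}
r_m-r_j=\frac{W_{J_j}(\theta_j)+o(1)}{(\partial_y\theta_j)^2},\qquad
W_J(\theta)=\frac{\partial_JH_\beta}{\partial_\theta H_\beta}=\frac{J}{\rho^2}\cot\theta-\frac{\cot\beta}{\rho}\csc\theta.
\end{equation}
At such a point we also have $|u_{j+1}|\asymp M|u_j|$. The function $\tilde W$ is obtained from $W$ by changing the sign of $\beta$.

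\medskip
\noindent{\it Step 2: most times are good.}
Call a dyadic interval $Q\subset[0,1]$ {\it even} if each of its $2^k$ equal subintervals has $\mu$-measure at most $2^{1-k}\mu(Q)$. The relative entropy of $\mu$ with respect to length is $O(\log m)$. If $Q$ is not even, the conditional distribution on its subintervals has relative entropy at least $c_k>0$. The chain rule for entropy therefore gives
$$\sum_{Q\ {\rm not\ even}}\mu(Q)\leq Ck\,c_k^{-1}\log m.$$
Let $k\to\infty$ so slowly that this is $o(m)$.

For a Pliss time $j$ of $y$, let $Q_j(y)$ be the dyadic interval that contains $y$ and has length $L$ with $\frac12<L|\partial_y\theta_j(y)|\leq1$. By (b), these intervals are distinct for fixed $y$. For fixed $j$, no point lies in more than two of them.

Measure sets of pairs $(y,j)$ by the product of $\mu$ with counting measure, and call this their mass. The pairs for which $Q_j(y)$ is not even have mass $o(m)$. On an even $Q_j(y)$, the function $\theta_j$ is nearly affine and $J_j$ is nearly constant. So $\theta_j$ lies in a given arc of fixed length $c_1$ on a $\mu$-proportion $O(c_1)$ of the interval.

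We use this twice. First, outside mass $O(c_1m)$, these pairs satisfy $|\sin\theta_j|\geq c_1$. That inequality implies $|J_{j+1}|\leq1-c_2$ for some $c_2>0$. Second, there is $c_3>0$ such that, when $|J_j|\leq1-c_2$, the inequality $|J_{j+1}|<c_3$ confines $\theta_j$ to two arcs of length $c_1$.

Call $(y,j)$ {\it good} if $j$ is a Pliss time of $y$, the interval $Q_j(y)$ is even, and
$$|\sin\theta_j|\geq c_1,\qquad c_3\leq|J_j|\leq1-c_2.$$
If $\eta'/\delta$ and $c_1$ are small enough, the pairs that are not good have mass at most $m/100$.

\medskip
\noindent{\it Step 3: matching scales.}
For each Pliss time $j\leq m/4$ of $y$ there is $j'\leq m/3$ with
$$M^{-1/2}\leq|\tilde u_{j'}|/|u_j|\leq M^{1/2}.$$
Each $j'$ serves at most two such $j$. Let $E_{jj'}$ be the set of $y$ for which this inequality holds, $j$ and $j+1$ are good, and $j'$ and $j'+1$ are good for the tilde objects. By step 2, $\sum_{j,j'}\mu(E_{jj'})\geq m/6$.

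A point $y\in E_{jj'}$ has four even intervals, $Q_j$, $Q_{j+1}$, $\tilde Q_{j'}$ and $\tilde Q_{j'+1}$. Fix $j$ and an interval $Q$. We claim that at most two values of $j'$ admit a point $y\in E_{jj'}$ with $Q_j(y)=Q$. Indeed, at such a point the length of $Q$ times $|\tilde u_{j'}|$ lies in $[M^{-0.6},M^{0.6}]$. Apply (a) at the largest such $j'$. It shows that $|\tilde u_i|\leq2M^{-2+2\delta}|\tilde u_{j'}|$ throughout $Q$ for $i\leq j'-2$, which proves the claim.

Hence the triples $(y,j,j')$ for which $\mu(E_{jj'}\cap Q_j(y))<\mu(Q_j(y))/200$ have mass at most $m/50$. The same bound holds for each of the other three intervals. Since $4/50<1/6$, we can choose $j$, $j'$ and $y_0\in E_{jj'}$ such that $E_{jj'}$ has $\mu$-proportion at least $1/200$ in all four intervals of $y_0$.

\medskip
\noindent{\it Step 4: the limit.}
Pass to a subsequence along which $\theta_j,J_j,\tilde\theta_{j'},\tilde J_{j'}$ converge at $y_0$. Let $J,\tilde J$ be the limiting heights, and let $\kappa\in[-\infty,\infty]$ be the limit of $\partial_y\tilde\theta_{j'}/\partial_y\theta_j$ at $y_0$. The conclusion (\ref{eq:rigid}) below is symmetric in the two sides, so in proving it we may assume that $|\kappa|\geq1$.

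Parametrize $Q_j(y_0)$ by $\theta=\theta_j(y_0)+\partial_y\theta_j(y_0)(y-y_0)$. By evenness, $E_{jj'}$ meets at least $2^k/400$ of its $2^k$ subintervals. So, along a subsequence, $E_{jj'}\cap Q_j(y_0)$ has a Hausdorff limit $\Theta$ of positive length.

On this set, insert (\ref{eq:W}) into (\ref{eq:match}) and multiply by $\partial_y\theta_j(y_0)^2$. The right side of (\ref{eq:match}) becomes $o(1)$. By (c), the terms that come from $r_j$ and $\tilde r_{j'}$ are within $o(1)$ of quadratic polynomials in $\theta$. The remaining terms are bounded, so the difference of these polynomials has a convergent subsequence. We obtain a polynomial $\Pi$ and a constant $\theta_*$ with
\begin{equation}\label{eq:identity}
W_J(\theta)-\kappa^{-2}\,\tilde W_{\tilde J}(\kappa\theta+\theta_*)=\Pi(\theta)
\end{equation}
on $\Theta$. Here $\kappa\theta+\theta_*$ is the limit of $\tilde\theta_{j'}$, and the second term is absent if $|\kappa|=\infty$. By analytic continuation, (\ref{eq:identity}) is an identity of meromorphic functions.

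Since $J\neq0$, the function $W_J$ has poles. So $\kappa$ is finite. Both terms on the left are bounded as ${\rm Im}\,\theta\to\pm\infty$, so $\Pi$ is constant. The functions $W_J$ and $\tilde W_{\tilde J}$ have the same least period, which is $\pi$ if $\cos\beta=0$ and $2\pi$ otherwise. So $\kappa=\pm1$. Their poles lie in $\pi\Z$, so $\theta_*\in\pi\Z$; put $b=-\cos\theta_*=\pm1$. Comparing the coefficients of $\cot\theta$ and $\csc\theta$ now gives $\tilde J=\kappa J$ and $(\kappa-b)\cos\beta=0$. Therefore
\begin{equation}\label{eq:rigid}
\kappa=\pm1,\qquad \tilde J=\kappa J,\qquad H_{-\beta}(\kappa\theta+\theta_*,\tilde J)=b\,H_\beta(\theta,J)\ \hbox{ for all }\theta.
\end{equation}

Let $J^+,\tilde J^+,\kappa^+$ be the corresponding limits at the times $j+1$ and $j'+1$. By the last identity, $\tilde J^+=bJ^+$ and $\partial_y\tilde J_{j'+1}/\partial_yJ_{j+1}\to b$ at $y_0$. On the other hand,
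$$\partial_y\theta_{j+1}\sim K\omega'(J^+)\,\partial_yJ_{j+1},\qquad \partial_y\tilde\theta_{j'+1}\sim-K\omega'(\tilde J^+)\,\partial_y\tilde J_{j'+1}.$$
As $\omega'>0$, the sign of $\kappa^+$ is $-b$. By the choice made in step 3, (\ref{eq:rigid}) also holds at the times $j+1$ and $j'+1$. It gives $\tilde J^+=\kappa^+J^+=-bJ^+$. Hence $J^+=0$, which contradicts $|J^+|\geq c_3$.
\end{proof}

\subsection{The entropy is non-zero}

Let $L_N$ be the mean of $\ell(0,N)/N$ over the sphere. Fix $\delta=\frac1{10}$ and take $\eta'\leq\frac1{10}$ as in lemma \ref{lem:cancel}. Choose $\eta\leq\delta\eta'/15$ small enough for lemma \ref{lem:fol}.

\begin{lemma}\label{lem:gap}
For each fixed $s>0$, uniformly in $N$,
$$L_N\leq C\big(s^{-1}L_N^2+sL_N^{1/2}\big)+o(1).$$
The constant $C$ does not depend on $s$.
\end{lemma}

\begin{proof}
Consider an orbit during the integer times of $[0,N]$. Call $t$ {\it trapped} if $f^tz\in A_{N-t}\cap B_t$. We first count trapped times, and then bound the loss in terms of them.

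If $f^tz\in A'_{N-t}$, then $t$ is the left endpoint of a subinterval whose loss exceeds $\eta/2$ times its length. Select non-overlapping intervals of this kind from left to right. Superadditivity of $\ell$ shows that there are at most $2\ell(0,N)/\eta$ such times $t$. Hence
$$\sum_t|A'_{N-t}|\leq CNL_N,\qquad\hbox{and similarly}\qquad\sum_t|B'_t|\leq CNL_N.$$
The sets $A_n'$ and $B_n'$ increase with $n$, so their areas are at most $CL_N$ when $n\leq N/2$. By lemma \ref{lem:indep}, the mean number of trapped times is therefore at most
\begin{equation}\label{eq:trapped}
CN\big(s^{-1}L_N^2+sL_N^{1/2}\big)+o(1)N.
\end{equation}

Call $[a,b]\subset[0,N]$ {\it slow} if $\ell(a,b)>\delta(b-a)$. Cut $[0,N]$ at every clean time that lies in no slow interval. By lemma \ref{lem:add}(2), each cut changes the total loss by $o(1)$. A piece of length one between two cuts has loss $o(1)$. The loss of any piece is at most its length. Thus
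\begin{equation}\label{eq:cut}
\ell(0,N)\leq o(1)N+2\,\#\{t:\ t\hbox{ is not clean or lies in a slow interval}\}.
\end{equation}

Fix a large $n_0$, and divide the slow intervals $[a,b]$, of length $n=b-a$, into three classes.

If $n<n_0$, the interval contains a time that is not clean, by lemma \ref{lem:add}(3). On average these intervals cover $o(1)N$ times.

The second class consists of the intervals that contain at least $\eta n$ trapped times. A subfamily with overlap at most two has the same union. So this union has at most $4/\eta$ times as many elements as there are trapped times.

Let $[a,b]$ belong to neither class. Let $t$ be its last time with $\ell(a,t)\leq\eta(t-a)$, and $t'$ its first time with $\ell(t',b)\leq\eta(b-t')$. Every time greater than $t$ and less than $t'$ is trapped. So $t'-t\leq\eta n+1$, and
$$\ell(a,t)\leq\eta n,\qquad\ell(t,b)\leq4\eta n.$$
Since $\ell(a,b)>\delta n$, both $t-a$ and $b-t$ are at least $m=\lfloor\delta n/3\rfloor$. Note that $4\eta n\leq\eta'm$. By (\ref{eq:join}), at the point $f^tz$ we have
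$$\sin\angle(v_{a-t},v_{b-t})\leq M^{-(\delta-5\eta)n}\leq M^{-2m}.$$
Together with (\ref{eq:angle}), this shows that $f^tz\in V_m(\eta')$. By lemma \ref{lem:cancel}, the intervals of the third class cover on average at most $CN\sum_{n\geq n_0}n\cdot n^{-3}\leq CN/n_0$ times.

As $n_0$ is arbitrary, (\ref{eq:trapped}) and (\ref{eq:cut}) prove the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:top}]
Fix a small $\epsilon>0$ and take $s=\epsilon^{3/4}$ in lemma \ref{lem:gap}. If $L_N\in[\epsilon,2\epsilon]$, we get $\epsilon\leq C\epsilon^{5/4}+o(1)$, which is false for large $K$. So for large $K$ no $L_N$ lies in this interval. For each fixed $N$ we have $L_N=o(1)$, by lemma \ref{lem:add}(3). Also $|L_{N+1}-L_N|\leq2/N$, so the sequence cannot jump over the interval once $N>2/\epsilon$. Hence $L_N<\epsilon$ for every $N$, when $K$ is large. The mean of the upper Lyapunov exponent is $\lim_N(1-L_N)\log M\geq(1-\epsilon)\log K$. By Pesin's formula, this mean is the entropy.
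\end{proof}

\noindent{\bf Remark.} The exponent never exceeds $\log M$. So it is $(1+o(1))\log K$ on a set of area $1-o(1)$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\omega$ and $R$ from lemma \ref{lem:return}. Take $K=K_0$ and an open ${\mathcal U}$ from Theorem \ref{thm:top}, applied with tolerance $\frac12$. Given a small $\nu$, put $\epsilon=(\nu/K)^2$. The return map of lemma \ref{lem:return} then has the form $T_{K,0}\circ S$ with $S\in{\mathcal U}$.

For this $\nu$, the cross-section persists when $k_1$, $k_2$, $I$ and the energy vary in a small open set. Its return map remains area-preserving and depends continuously on these four quantities in the $C^4$ topology. So each of these maps has a positive exponent on a set of positive area. The return times are bounded. By Fubini's theorem, the Euler flow has a positive exponent on a set of positive measure in $\g^*$, and lemma \ref{lem:euler} completes the proof.
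\end{proof}

\section{The case of arbitrary left-invariant metrics}\label{sec:all}

We first transplant the kicked top into a potential well in the plane. We then find this well among the Euler flows of an arbitrary metric on a group of jets.

\subsection{A polynomial potential}

We use Turaev's approximation theorem~\cite{Tu}: a smooth symplectic embedding of a disc in $\R^2$ can be approximated, in any $C^r$ norm on compact subsets, by compositions of maps $(x,y)\mapsto(y+c,-x+V'(y))$ with $V$ a polynomial.

\begin{lemma}\label{lem:pot}
There are a polynomial $\phi$ on $\R^2$, a compact set ${\mathcal K}\subset T^*\R^2$ and an integer $r$ with the following property. Every hamiltonian that is $C^r$-close to $\frac12(|p|^2+\phi(x)^2)$ on ${\mathcal K}$ has a positive Lyapunov exponent on an invariant subset of ${\mathcal K}$ of positive volume.
\end{lemma}

\begin{proof}
Take $\omega(J)=J$, $\beta=\pi/2$ and $K$ large. A point $z$ of the great circle $\{H_\beta=J\}$ is fixed by $T_{K,\alpha}\circ R$ for a suitable $\alpha$. The trace of the derivative there is $K\partial_\theta H_\beta(z)+O(1)$, and $\partial_\theta H_\beta$ takes both signs on this circle. So we can choose $z$ with trace $\frac12$. After a small perturbation of $R$ we get a smooth map $f$, covered by Theorem \ref{thm:top}, for which $z$ is an elliptic fixed point with non-zero twist.

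Let $D_0$ be a small disc about $z$. By Moser's theorem~\cite{Mo}, there is a smaller disc $D_1$ about $z$ such that every area-preserving map close to $f$, in a sufficiently high $C^r$ norm, has an invariant disc between $D_1$ and $D_0$. By Theorem \ref{thm:top}, such a map has positive exponents on a set of area greater than $|D_0|$. So it has them on an invariant set of positive area outside $D_1$.

Identify $S^2-\{z\}$ symplectically with an open disc in the plane. Let $D_2$ be a closed disc in it whose interior contains the closure of $S^2-D_1$. Let $F:D_2\to\R^2$ be area-preserving and close to $f$. Cutting off a generating function of $f^{-1}F$ gives an area-preserving map of the sphere that is close to $f$ and equals $F$ outside $D_1$. Hence $F$ has positive exponents on an invariant set of positive area.

The maps in Turaev's theorem are compositions of vertical shears and quarter turns. A vertical shear is the limit of a short pulse of force, and a quarter turn is produced by a harmonic oscillator. So some such $F$ is the period map of an equation
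$$Y''=-\partial_YW(s,Y),$$
with $W$ smooth and periodic in $s$, of period $L$ say. On the cylinder $(\R/L\Z)\times\R$, consider the metric
$$\big(1-2\epsilon^2W(s,u/\epsilon)\big)(\d s^2+\d u^2).$$
Take $s$ as time and $(Y,P)=(u,p_u)/\epsilon$ as coordinates. Its unit-speed geodesics then have the hamiltonian $\frac12P^2+W+O(\epsilon^2)$, up to a constant. Fix $\epsilon$ so small that their period map is still close to $f$.

The cylinder is conformal to the punctured plane. By the Maupertuis principle, these geodesics are the trajectories, on one energy level, of a hamiltonian $\frac12|p|^2+V(x)$ over a compact annulus. After adding a constant, $V$ is positive. For nearby hamiltonians and nearby energies, the period map preserves $\d u\wedge\d p_u$ and is still close to $f$. Finally, choose a polynomial $\phi$ that approximates $\sqrt{2V}$ on the annulus with enough derivatives.
\end{proof}

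\subsection{Groups of jets}

Let $d\geq\max(2,\deg\phi)$, and let ${\mathcal P}$ be the space of polynomial maps $\R^2\to\R^3$ of degree at most $d$. Let $\g_d=\R^2\ltimes{\mathcal P}^*$, where ${\mathcal P}^*$ is abelian and $\R^2$ acts by the transposes of the directional derivatives. This Lie algebra is nilpotent and metabelian. Its structure constants are integers, so its group has lattices. We have $\g_d^*=\R^2\times{\mathcal P}$, and for each $F\in{\mathcal P}$ the map
$$\Phi_F:T^*\R^2\to\g_d^*,\qquad \Phi_F(x,p)=(p,\,F(x+\cdot)),$$
is Poisson.

\begin{proof}[Proof of Theorem \ref{thm:all}]
Let $h$ be any positive-definite quadratic form on $\g_d^*$. Linear changes of variable in $\R^2$ induce automorphisms of $\g_d$. So we may assume that
$$h(p,w)=\tfrac12|p|^2+\langle p,Aw\rangle+h(0,w)$$
for constant maps $w\in\R^3$, where $A:\R^3\to\R^2$ is linear. Choose $w\in\ker A$ with $h(0,w)=\frac12$, and put $F_\tau(x)=\phi(\tau x)\,w$.

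Use $(\tau x,p)$ as coordinates; this only rescales time. The Taylor coefficients of $F_\tau$ of positive order are $O(\tau)$. So, as $\tau\to0$, the function $h\circ\Phi_{F_\tau}$ converges to $\frac12(|p|^2+\phi^2)$, with all derivatives, on compact sets. Fix a small $\tau$. Then lemma \ref{lem:pot} applies to $h\circ\Phi_F$ for all $F$ in an open neighbourhood of $F_\tau$.

For almost every such $F$, the two partial derivatives of $F$ are linearly independent in ${\mathcal P}$. Then $\Phi_F$ is an immersion, and it carries bounded orbits with a positive exponent to Euler orbits with a positive exponent. The map $(F,x,p)\mapsto\Phi_F(x,p)$ is a submersion, so these Euler orbits fill a set of positive measure in $\g_d^*$. By lemma \ref{lem:euler}, the metric defined by $h$ has positive Liouville entropy on every compact quotient.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} M. Benedicks and L. Carleson, {\it The dynamics of the H\'enon map}, Ann. of Math. 133 (1991).

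\bibitem{BT} P. Berger and D. Turaev, {\it On Herman's positive entropy conjecture}, Adv. Math. 349 (2019).

\bibitem{BCI} D. Burago, D. Chen and S. Ivanov, {\it Flexibility of sections of nearly integrable Hamiltonian systems}, arXiv:2009.11651.

\bibitem{B1} L. T. Butler, {\it Zero entropy, non-integrable geodesic flows and a non-commutative rotation vector}, Trans. Amer. Math. Soc. 355 (2003).

\bibitem{B2} L. T. Butler, {\it Invariant metrics on nilmanifolds with positive topological entropy}, Geom. Dedicata 100 (2003).

\bibitem{B3} L. T. Butler, {\it Positive-entropy Hamiltonian systems on nilmanifolds via scattering}, arXiv:1402.2122.

\bibitem{BG} L. T. Butler and V. Gelfreich, {\it Positive-entropy geodesic flows on nilmanifolds}, arXiv:0709.4646.

\bibitem{HKS} F. Haake, M. Ku\'s and R. Scharf, {\it Classical and quantum chaos for a kicked top}, Z. Phys. B 65 (1987).

\bibitem{HK} S. Hurder and A. Katok, {\it Differentiability, rigidity and Godbillon--Vey classes for Anosov flows}, Publ. Math. IH\'ES 72 (1990).

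\bibitem{LSSW} F. Ledrappier, M. Shub, C. Sim\'o and A. Wilkinson, {\it Random versus deterministic exponents in a rich family of diffeomorphisms}, J. Stat. Phys. 113 (2003).

\bibitem{MSS} R. Montgomery, M. Shapiro and A. Stolin, {\it Chaotic geodesics in Carnot groups}, arXiv:dg-ga/9704013.

\bibitem{Mo} J. Moser, {\it On invariant curves of area-preserving mappings of an annulus}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1962).

\bibitem{OAI} OpenAI, {\it Positive metric entropy for the standard map at large parameters}, preprint, September 2026, github.com/openai/math.

\bibitem{Pesin} Ya. B. Pesin, {\it Characteristic Lyapunov exponents and smooth ergodic theory}, Russian Math. Surveys 32 (1977).

\bibitem{Sl} S. Slijep\v{c}evi\'c, {\it Positivity of metric entropy of the standard map at large parameters}, arXiv:2611.09361.

\bibitem{Tu} D. Turaev, {\it Polynomial approximations of symplectic dynamics and richness of chaos in non-hyperbolic area-preserving maps}, Nonlinearity 16 (2003).

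\bibitem{S2} {\it Positive Liouville entropy near the round two-sphere}, arXiv:2612.10547.

\end{thebibliography}

\end{document}
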